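\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fpb}{{\overline{\mathfrak p}}}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fN}{\mathfrak N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\bfe}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\half}{\tfrac12}
\newcommand{\rsum}{{\sum}^{*}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}
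\DeclareMathOperator{\re}{Re}

\newtheorem{introtheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Non-vanishing of almost all twists]{Non-vanishing of almost all twisted central $L$-values for $\GL(n)$ in large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq2$ we prove that a regular algebraic cuspidal representation of $\GL(n)$, over a number field containing an imaginary quadratic field $K$, has non-zero central $L$-value for $100\%$ of its twists by Hecke characters of $K$ of any fixed large weight of the appropriate parity. We prove the same for the Dirichlet twists of Rankin-Selberg convolutions with CM forms of large weight. No self-duality or ordinarity is assumed.
\end{abstract}

\maketitle

\tableofcontents

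\section{Introduction}

Kummer's congruences between Bernoulli numbers were the first sign that the values of an $L$-function at different integers are tied together modulo primes. Today such congruences are recorded by $p$-adic $L$-functions. Apart from their role in Iwasawa theory, they also say something about complex $L$-functions, because a number congruent to a unit is not zero.

For a unitary cuspidal representation $\pi$ of $\GL(n)$ one expects $L(\half,\pi\otimes\chi)\neq0$ for all finite order characters $\chi$ outside a set of density zero. Analytic methods produce infinitely many such $\chi$ for $n\leq4$, and stop there. For special classes of $\pi$, $p$-adic $L$-functions give non-vanishing in every degree. However, they only see characters of $p$-power conductor for one fixed $p$, and these form a set of density zero.

In this article we prove the density one statement in every degree, for a class which contains a twist of every regular algebraic cuspidal representation over the fields we consider. The idea is to use Kummer congruences at all large primes at once, and to control them by the heights of the $L$-values.

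Let $K\subseteq\BC$ be an imaginary quadratic field, $F/K$ any finite extension, and $n\geq2$. Write $\Sigma$ for the set of $K$-embeddings $F\to\BC$. We call a unitary cuspidal automorphic representation $\pi$ of $\GL_n(\BA_F)$ {\em positive} if, for each $\tau\in\Sigma$, the component $\pi_\tau$ is unitarily induced from characters $(z/|z|)^{2\kappa_{\tau,i}}$ with
$$
\kappa_{\tau,1}>\cdots>\kappa_{\tau,n}>0,\qquad \kappa_{\tau,i}\in\half+\BZ.
$$
By the purity lemma \cite[Lemme 4.9]{Clo}, every regular algebraic cuspidal representation, normalized to be unitary, becomes positive after twisting by a unitary Hecke character of $K$ of infinity type $(z/|z|)^m$, for all large $m$ of one parity. Characters of $K$ are always composed with $N_{F/K}\circ\det$.

\begin{introtheorem}\label{intro:A}
If $\pi$ is positive, then $L(\half,\pi\otimes\chi)\neq0$ for $100\%$ of the finite order Hecke characters $\chi$ of $K$, ordered by the norm of the conductor.
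\end{introtheorem}

Our Main Theorem \ref{thm:main} gives explicit bounds for the number of exceptions, with a power saving for prime conductors, and also treats Dirichlet characters. Since finite intersections of sets of density one have density one, simultaneous non-vanishing for finitely many $\pi$ follows.

Over an arbitrary number field $F_0$ we obtain a statement on Rankin-Selberg convolutions. Let $\pi_0$ be the unitary normalization of a regular algebraic cuspidal representation of $\GL_n(\BA_{F_0})$, $n\geq2$. Assume that $K\not\subseteq F_0$ and that the base change of $\pi_0$ to $F_0K$ is cuspidal, which excludes only finitely many $K$. Let $w_0$ be the largest $|m|$ such that $(z/|z|)^m$ occurs in an archimedean parameter of this base change.

\begin{introtheorem}\label{intro:B}
Let $w\equiv w_0\pmod 2$.
\begin{itemize}
\item[(i)] If $w\geq w_0+2$, then $L(\half,\pi_0\times g)\neq0$ for $100\%$ of the newforms $g$ of weight $w$ with complex multiplication by $K$, ordered by level.
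\item[(ii)] If $w\geq w_0+6$ and $g$ is any such newform, then $L(\half,(\pi_0\times g)\otimes\chi)\neq0$ for $100\%$ of the primitive Dirichlet characters $\chi$, ordered by conductor.
\end{itemize}
\end{introtheorem}

Here $g$ has arbitrary nebentypus, and $g$ and $\chi$ are regarded over $F_0$ by base change. For example, by \cite{NT} Theorem \ref{intro:B} applies to $\Sym^mE$ for every non-CM elliptic curve $E/\BQ$ and every $m\geq1$, with $w_0=m$. Positivity is essential to our method: we prove nothing about the Dirichlet twists of $\Sym^mE$ itself.

The starting point of this work is a question of Januszewski \cite{Jan15}. He observed that over fields with complex places his Rankin-Selberg measure has \lq phantom components\rq{}, which belong to no critical point of the given $L$-function, and asked if they have arithmetic content. We use a different modular symbol, and components of this kind drive our proof. Theorem \ref{intro:A} includes the case $\min\kappa_{\tau,i}=\half$, where the centre is the only critical point. We then compare $L(\half,\pi\otimes\chi)$ with twists by Hecke characters of infinity type $\bar z^{-k}$, which are not Tate twists.

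The proof has three steps. First we express all relevant twisted values as periods of Eisenstein series over one compact cycle, which does not depend on the twist. Cutting this cycle into simplices turns each period into an explicit polynomial in Eisenstein-Kronecker numbers (Theorem \ref{thm:formula}). Next, let $\chi$ have conductor $\fg\fq$, where $\fq$ has large prime norm $p$. Our formula shows that the central value for $\chi$ is congruent, modulo a prime above $p$, to a non-central value of conductor $\fg$. The latter is non-zero, and its height grows only logarithmically with the norm of $\fg$. Finally, a non-zero algebraic number of small height is divisible by few primes. So for each $\fg$ few central values can vanish.

We briefly review earlier work. Infinitely many non-vanishing twists were obtained for $\GL(2)$ by Shimura \cite{Shim} and Rohrlich \cite{Ro}, for $\GL(3)$ by Luo \cite{Luo} following Barthel and Ramakrishnan \cite{BR}, and for $\GL(4)/\BQ$ by Radziwi\l\l{} and Yang \cite{RY}. The last result gives at least $Q^2/\log^4Q$ characters of conductor about $Q$. For elliptic curves over $\BQ$ and prime conductors, density one follows from Chinta's averages over Galois orbits \cite{Ch}. The closest results in large degree are those of Januszewski \cite{Jan17}, Dimitrov, Januszewski and Raghuram \cite{DJR}, and Eischen \cite{Ei}. From them we take the idea of comparing central and non-central values $p$-adically. There the prime $p$ is fixed.

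Our formula is modelled on Shintani's \cite{Shin} and on the Eisenstein cocycles of Sczech \cite{Scz} and Colmez \cite{Col}. Its analogue for Hecke characters is a theorem of Bergeron, Charollois and Garc\'ia \cite{BCG}; see also Kings and Sprang \cite{KS}. Our kernel is essentially the differential form of \cite{BCG}, taken on a space of matrices, where it unfolds to the zeta integral of Godement and Jacquet \cite{GJ}. The use of an auxiliary prime goes back to Cassou-Nogu\`es \cite{CN}. Liu \cite{Liu} recently used Eisenstein-Kronecker classes to construct $p$-adic $L$-functions for ordinary representations of $\GL(n)\times\GL(n)$, with non-vanishing results in $\BZ_p$-towers.

The paper is organized as follows. Sections \ref{sec:notation} and \ref{sec:modules} fix the notation and the coefficient modules. Section \ref{sec:main} states the Main Theorem. Section \ref{sec:EK} collects what we need on Eisenstein-Kronecker numbers, and section \ref{sec:coh} proves the formula for the $L$-values. In section \ref{sec:cong} we deduce congruences and height bounds, and in section \ref{sec:count} we count the exceptional characters.

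\section{Notation}\label{sec:notation}

We regard $\Qb$ as a subfield of $\BC$, and write $\bpi=3.14\dots$. The field $K$ has ring of integers $\OO$, discriminant $-D$ and class number $h_K$. We write $\Tr=\Tr_{K/\BQ}$, and $\fN$ for the absolute norm. For each prime $q$ let $\bfe_q$ be the character of $\BQ_q/\BZ_q$ such that $\bfe=\prod_q\bfe_q$ equals $\exp(2\bpi it)$ at $t\in\BQ$. The absolute logarithmic Weil height is denoted $\hgt$. Unless stated otherwise, implied constants depend only on $K$, $F$ and $\pi$.

Put $d=[F:K]$ and $N=dn^2$. We consider $V=M_n(F)$ as a $K$-vector space of dimension $N$, with the lattice $\Lambda=M_n(\OO_F)$ and the forms
$$
\langle\xi,x\rangle=\Tr_{F/K}\tr(\xi x),\qquad \nu(x)=N_{F/K}\det(x).
$$
The polynomial $\nu$ is homogeneous of degree $nd$. We set
$$
V_\BC=V\otimes_K\BC=\prod_{\tau\in\Sigma}M_n(\BC),\qquad G_\infty=V_\BC^\times,\qquad G_f=\GL_n(\BA_{F,f}),
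$$
and write $x^\dagger$ for the conjugate transpose on $V_\BC$.

A {\em Hecke character of type $(j,k)\in\BZ^2$} is a locally constant character $\psi:\BA_{K,f}^\times\to\Qb^\times$ with
$$
\psi(\alpha)=\alpha^{-j}\bar\alpha^{k},\qquad\alpha\in K^\times.
$$
It is the finite part of an idele class character with infinite component $z^j\bar z^{-k}$. Type $(0,0)$ means finite order. We write $L(s,\pi\otimes\psi)$ for the finite part of the standard $L$-function of $\pi\otimes(\psi\circ\nu)$.

If $p$ splits in $K$ and $\iota:\Qb\to\BC_p$ is an embedding, then $\fp$ denotes the prime of $K$ induced by $\iota$. We identify $K_\fp=K_\fpb=\BQ_p$, so that $x_\fp=\iota(x)$ and $x_\fpb=\iota(\bar x)$ for $x\in K$. Congruences in $\BC_p$ are taken modulo the maximal ideal of its valuation ring.

\section{Coefficient modules}\label{sec:modules}

From now on $\pi$ is positive. Put $\kappa(\pi)=\min_\tau\kappa_{\tau,n}$ and
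$$
\lambda_{\tau,i}=\kappa_{\tau,i}-(n-i)-\half,\qquad|\lambda|=\sum_{\tau,i}\lambda_{\tau,i}.
$$
Positivity says precisely that each $\lambda_\tau$ is a partition. Hence the irreducible holomorphic representation $(\rho,W)$ of $G_\infty$ of highest weight $\lambda$ extends to a polynomial map $\rho:V_\BC\to\End(W)$. This map is homogeneous of degree $|\lambda|$, and is divisible by $\nu^2$ if $\kappa(\pi)\geq\frac52$. We let $G_\infty$ act on $M=W\otimes W$ by
$$
M(g)=\nu(g)^n\,\rho(g)\otimes\rho(g^\dagger)^{-1}.
$$
A rational model of $\rho$ gives $M$ a $\Qb$-structure stable under $\GL_n(F)$.

Let $\mathcal C\subseteq V_\BC$ be the cone of positive definite Hermitian elements, with the action $g\cdot h=ghg^\dagger$. The space $X=\mathcal C/\BR_{>0}$ has dimension $N-1$. For a sufficiently small compact open subgroup $U\subseteq G_f$ we obtain an oriented manifold
$$
\mathscr X(U)=\GL_n(F)\backslash X\times G_f/U
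$$
with local systems $M$ and $M^\vee$.

Put $\Pi=\pi\otimes|\det|^{n/2}$. Then $\Pi_\tau$ is induced from the characters
$$
z^{\lambda_{\tau,i}+n+\frac{n+1}2-i}\;\bar z^{-(\lambda_{\tau,i}+\frac{n+1}2-i)},
$$
so $\Pi_\infty$ has the infinitesimal character and the central character of $M$. By \cite[\S3.5, in particular Lemmes 3.14 and 3.15]{Clo}, the representation $\Pi_f$ occurs in the interior cohomology $\varinjlim_UH^b_!(\mathscr X(U),M^\vee)$ for some $b$. By \cite[Th\'eor\`eme 3.13]{Clo} it has a model over $\Qb$, and the embedding into cohomology may be chosen over $\Qb$.

Poincar\'e duality is perfect on interior cohomology. Consequently, for $\Qb$-rational vectors $v\in\Pi_f^U$ and $v^\vee\in(\Pi_f^\vee)^U$ there are $\Qb$-rational classes
$$
\omega\in H_{\rm c}^{N-1-b}(\mathscr X(U),M),\qquad\omega'\in H_{\rm c}^{b}(\mathscr X(U),M^\vee)
$$
such that
\begin{equation}\label{eq:coefficient}
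(\omega,y\omega')=\langle v^\vee,\Pi_f(y)v\rangle,\qquad y\in G_f.
\end{equation}
Here $G_f$ acts by right translation. The pairing on the left is integration over $\GL_n(F)\backslash X\times G_f$, where $U$ has volume $1$.

\section{The Main Theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Let $n\geq2$, let $\pi$ be a positive cuspidal representation of $\GL_n(\BA_F)$, and let $Q\geq3$.
\begin{itemize}
\item[(i)] The number of finite order Hecke characters $\chi$ of $K$ with conductor of norm at most $Q$ and $L(\half,\pi\otimes\chi)=0$ is
$$
O\big(Q^2\exp(-\tfrac13\sqrt{\log Q})\big).
$$
The number of those with prime conductor is $O(Q^{3/2}\log^3Q)$.
\item[(ii)] Assume $\kappa(\pi)\geq\frac52$. For some $c>0$, the number of primitive Dirichlet characters $\chi$ with conductor at most $Q$ and $L(\half,\pi\otimes(\chi\circ N_{K/\BQ}))=0$ is
$$
O\big(Q^2(\log Q)^{-c}\big).
$$
For all but finitely many primes $p$ split in $K$, no character modulo $p$ of order $p-1$ is among them.
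\end{itemize}
\end{thm}

In both parts the total number of characters is $\asymp Q^2$, and the number with prime conductor is $\asymp Q^2/\log Q$. In particular Theorem \ref{intro:A} follows.

To deduce Theorem \ref{intro:B}, let $\pi_F$ be the base change \cite{AC} of $\pi_0$ to $F=F_0K$. The newforms $g$ correspond bijectively to the unitary Hecke characters $\psi_g$ of $K$ of infinity type $(z/|z|)^{w-1}$, and the level of $g$ is $D$ times the norm of the conductor of $\psi_g$. We have $L(s,\pi_0\times g)=L(s,\pi_F\otimes\psi_g)$. The representation $\pi=\pi_F\otimes\psi_g$ is positive, with $\kappa(\pi)\geq(w-1-w_0)/2$. This gives (ii). For (i), fix one $g$. The other characters are the $\psi_g\chi$ with $\chi$ of finite order, and the conductors of $\chi$ and $\psi_g\chi$ agree up to a bounded factor.

\section{Eisenstein-Kronecker formalism}\label{sec:EK}

We fix a prime $\ell$ with $\ell^2>3N$ which is inert in $K$ and unramified in $F$, and above which $\pi$ is unramified.

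\subsection{Regularized sums}

We call $\varphi:K\to\Qb$ {\em basic} if it is the restriction of a Schwartz function $\varphi^\ell\otimes\varphi_\ell$ on $\BA_{K,f}$ with
\begin{equation}\label{eq:basic}
\varphi_\ell(x)=\one_{x_0+\ell^{c-1}\OO_\ell}(x)\,\bfe_\ell(\ell^{-c}\Tr(yx)),\qquad c\geq2,\quad x_0,y\in\OO_\ell^\times.
\end{equation}
Such a function is supported on a lattice and vanishes at $0$. It satisfies $\varphi(x+t)=\zeta\varphi(x)$ for some $t\in K$ and some root of unity $\zeta\neq1$. A function on $K^r$ is {\em basic} if it is a product $\prod_i\varphi_i(x_i)$ of basic functions.

A {\em symbol of order $B\geq0$} is a smooth function $f$ on $(\BC^\times)^r$ such that, on each region $\min_i|x_i|\geq\delta>0$,
$$
|\partial_1^{\alpha_1}\cdots\partial_r^{\alpha_r}f(x)|\leq C_{\alpha,\delta}\,(1+|x|)^B\prod_i(1+|x_i|)^{-|\alpha_i|}.
$$
Here $\partial_i^{\alpha_i}$ is any real partial derivative in $x_i$. The best constants $C_{\alpha,\delta}$ define a topology on the symbols of order $B$. Symbols form an algebra, which contains the functions $1/x_i$ and all smooth homogeneous functions on $\BC^r\setminus\{0\}$.

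\begin{lem}\label{lem:sum}
Let $\Phi$ be a linear combination of basic functions on $K^r$, and let $f$ be a symbol. Then $\sum_x\Phi(x)f(x)|x|^{-2s}$ extends to an entire function of $s$. Its value $\rsum\Phi f$ at $s=0$ is continuous in $f$ on the symbols of each order. It equals the usual sum if that converges absolutely. If $\Phi=\prod\varphi_i(x_i)$ is basic and $f=\prod f_i(x_i)$, then $\rsum\Phi f=\prod_i\rsum\varphi_if_i$.
\end{lem}

\begin{proof}
We may assume that $\Phi$ is basic, with $\varphi_i(x+t_i)=\zeta_i\varphi_i(x)$. We cut off $f$ smoothly near the hyperplanes $x_i=0$, without changing it on the support of $\Phi$. Put
$$
D_if(x)=\frac{\zeta_i}{1-\zeta_i}\big(f(\dots,x_i+t_i,\dots)-f(x)\big).
$$
If $\sum\Phi f$ converges absolutely, then $\sum\Phi\,D_if=\sum\Phi f$. If $f$ has order $B$, then $(D_1\cdots D_r)^mf$ is bounded by a constant times $\prod_i(1+|x_i|)^{B-m}$. Applying this to $f|x|^{-2s}$ with large $m$ gives the continuation, together with the absolutely convergent expression
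\begin{equation}\label{eq:parts}
\rsum\Phi f=\sum_x\Phi(x)\,(D_1\cdots D_r)^mf(x),\qquad m>B+2.
\end{equation}
All assertions follow from it.
\end{proof}

By continuity, $\rsum$ commutes with differentiation and integration in parameters. It also preserves holomorphic dependence on parameters.

\subsection{Sizes}

Fix $\Omega\in\BC^\times$ such that the invariants $g_2/4$ and $g_3/4$ of the lattice $\Omega\OO$ are algebraic integers. Let $\wp$ be its Weierstrass function. For $a\geq1$, $b\geq0$ and a Schwartz function $\varphi$ with $\varphi(0)=0$, we set
$$
E_{a,b}(\varphi)=\frac{(a-1)!}{\Omega^{a+b}}\Big(\frac{2\bpi}{\sqrt D}\Big)^{b}\;\sum_x\varphi(x)\frac{\bar x^b}{x^a}|x|^{-2s}\Big|_{s=0}.
$$
For $z\in\BC\setminus\OO$ we define $E_{a,b}(z)$ by the same sum over $z+\OO$, and put $E_a=E_{a,0}$. We use the following classical facts, see \cite[Chapters VI and VIII]{We} and \cite[II.3]{dS}.
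\begin{itemize}
\item[(E1)] The odd periodic function $E_1(z)$ differs from the Weierstrass zeta function at $\Omega z$ by an $\BR$-linear function. We have $E_2(z)=\wp(\Omega z)+s_2$ with $s_2\in\Qb$, and $E_{a+1,b}=-\Omega^{-1}\partial_zE_{a,b}$.
\item[(E2)] $E_{b+1,b}$ is a polynomial of degree $b+1$ in $E_1,\dots,E_{2b+1}$, with rational coefficients.
\item[(E3)] If $\varphi(0)=\hat\varphi(0)=0$, then $E_{a,b}(\varphi)=\pm E_{b+1,a-1}(\hat\varphi)$. Here $\hat\varphi$ is the Fourier transform for the pairing $\bfe(\Tr(x\bar y/\sqrt{-D}))$, under which $\widehat\OO$ is self-dual.
\end{itemize}

\begin{lem}\label{lem:size}
For each $a_0$ there is an integer $C\geq2$ with the following property. Let $\varphi$ be basic, supported on $J^{-1}\OO$ and periodic modulo $J\OO$, for an integer $J\geq1$. Assume that its non-zero values are $m$-th roots of unity. Let $a\leq a_0$ and $w=a+b$. Then $(CJ)^{Cw}E_{a,b}(\varphi)$ is an algebraic integer, all of whose conjugates have absolute value at most $(CJw)^{2Cw}$. It lies in a number field unramified outside $CJm$.
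\end{lem}

\begin{proof}
If $b\geq a$ we apply (E3). The function $\hat\varphi$ vanishes at $0$, is supported on $J^{-1}\OO$ and is periodic modulo $J\OO$. The values of $J^2\hat\varphi$ are sums of at most $J^4$ roots of unity of order dividing $mJ^2$. In either case we now decompose into cosets modulo $J\OO$ and rescale by $J$. It remains to bound $E_{a',b'}(z)$, where $a'+b'=w$, $b'<a'$, $b'<a_0$, and $z\in K/\OO$ has order $o$ with $1<o\mid J^2$.

Differentiating (E2) shows that $E_{a',b'}$ is a polynomial of degree at most $a_0$ in $E_1,\dots,E_w$. Its coefficients have bounded denominator, and their absolute values sum to $O(a_0^w)$. For $i\geq3$, the function $E_i=\pm\wp^{(i-2)}$ is a polynomial over $\BZ$ of degree at most $i$ in $\wp$, $\wp'$ and $g_2/2$. Since $\wp''=6\wp^2-g_2/2$, the absolute values of its coefficients sum to at most $(7i)^i$.

It therefore suffices to treat $\wp$, $\wp'$ and $E_1$. The division polynomials show that $o^2\wp(\Omega z)$ is integral. The conjugates of $\wp(\Omega z)$ are abscissae of $o$-torsion points on finitely many fixed curves, so they are $O(o^2)$. The Weierstrass equation gives corresponding bounds for $\wp'$. Finally,
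$$
oE_1(z)=\sum_{i=1}^{o-2}\big(E_1(z)+E_1(iz)-E_1((i+1)z)\big).
$$
By the addition theorem, each summand lies in the field of $o$-torsion points, and its square is a sum of three values of $\wp$ at such points. Hence $o^2E_1(z)$ is integral, and the conjugates of $E_1(z)$ are $O(o)$. The field of $o$-torsion points is unramified outside $o$ and a fixed finite set of primes.
\end{proof}

\subsection{$p$-adic interpolation}

Let $p\neq\ell$ be a split prime at which the chosen Weierstrass model of $\BC/\Omega\OO$ has good reduction, and fix $\iota:\Qb\to\BC_p$. For $f:\BF_p^2\to\Qb$, regarded as a function on $\BZ_p^2$, define a Schwartz function on $K\otimes\BQ_p$ by
$$
f^\sharp(x)=\one_{\BZ_p}(x_\fpb)\int_{\BZ_p}f(r,x_\fpb)\,\bfe_p(rx_\fp)\,dr.
$$
Note that $1^\sharp=\one_{\OO_p}$. The next lemma is a form of Katz's Eisenstein measure \cite{Ka76}. We include its derivation in our normalization.

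\begin{lem}\label{lem:katz}
There are units $u_1,u_2\in\OO_{\BC_p}^\times$, depending only on $\iota$, with the following property. Let $\varphi^p$ be a Schwartz function away from $p$, with $\iota$-integral values and with $\ell$-component \eqref{eq:basic}. Then there is an $\OO_{\BC_p}$-valued measure $\mu$ on $\BZ_p^2$ such that, for all $f$, $a\geq1$ and $b\geq0$,
$$
\int\iota f(r,m)\,r^{a-1}m^b\,d\mu(r,m)=u_1^au_2^b\;\iota E_{a,b}(\varphi^p\otimes f^\sharp).
$$
\end{lem}

\begin{proof}
Choose a $\BZ$-basis of $\OO$ with $\omega_1\in\fp^2$, $\omega_2\in\fpb^2$, and with $z_0=\omega_1/\omega_2$ in the upper half plane. We fix this basis modulo $p^2$, independently of $\varphi^p$. Since $\SL_2(\BZ)\to\SL_2(\BZ/p^2\ell)$ is surjective, we can also arrange that $\omega_2\notin\BF_\ell x_0$ and $\Tr(y\omega_2)\neq0$ modulo $\ell$.

Put $\varphi=\varphi^p\otimes f^\sharp$ and
$$
\tilde\varphi(m,r)=\int_{\BA_{\BQ,f}}\varphi(m\omega_1+m'\omega_2)\,\bfe(rm')\,dm'.
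$$
By the conditions modulo $\ell$, this vanishes if $m=0$ or $r=0$. Its prime-to-$p$ factor $\tilde\varphi^p$ is $\iota$-integral. Its factor at $p$ is $f(\beta r,\alpha m)$, supported on $\BZ_p^2$, for fixed $\alpha,\beta\in\BZ_p^\times$. For $z$ in the upper half plane set
$$
G_{a,b}(z)=\frac{(a-1)!}{(-2\bpi i)^a(\bar z-z)^b}\;\rsum\varphi(m\omega_1+m'\omega_2)\frac{(m\bar z+m')^b}{(mz+m')^a}.
$$
This Eisenstein series has weight $a+b$ for $\Gamma(J)\cap\Gamma_1(p^2)$, where $J$ is prime to $p$ and depends only on $\varphi^p$. Direct computation gives
$$
\delta G_{a,b}=G_{a+1,b+1},\qquad\Big(\frac{2\bpi i}{\Omega\omega_2}\Big)^{a+b}G_{a,b}(z_0)=(-1)^{a+b}E_{a,b}(\varphi),
$$
where $\delta$ is the Maass-Shimura operator. In \eqref{eq:parts} we may take differences along a multiple of $\omega_2$. Thus we may sum over $m'$ first, and polynomials in $m'$ contribute nothing. If $a=1$ or $b=0$, Lipschitz's formula then shows that $G_{a,b}$ is a holomorphic modular form with expansion
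\begin{equation}\label{eq:qexp}
\sum_{mr>0}\sgn(m)\,\tilde\varphi(m,r)\,r^{a-1}m^bq^{mr}.
\end{equation}

We now invoke Katz's comparison theorem, \cite[Chapters V and VIII]{Ka76} and \cite[Theorem 2.6.7]{Ka78}. Let $G$ be a holomorphic modular form of weight $w$ for $\Gamma(J)\cap\Gamma_1(p^2)$ with algebraic coefficients. Then $(q\frac d{dq})^t\iota G$ is a generalized $p$-adic modular function for all $t\geq0$. Such functions can be evaluated at $\BC/\OO$, equipped with the level $J$ structure given by our basis and with a trivialization of its formal group compatible with the $\fp^2$-torsion point $\omega_2/p^2$. This evaluation is bounded by the supremum norm of the $q$-expansion. Its value on $(q\frac d{dq})^t\iota G$ is
$$
\Omega_p^{w+2t}\;\iota\Big(\Big(\frac{2\bpi i}{\Omega\omega_2}\Big)^{w+2t}\delta^tG(z_0)\Big),
$$
where the unit $\Omega_p$ depends only on the trivialization.

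Hence for all $a,b$ the series \eqref{eq:qexp} is a $p$-adic modular function, with value $(-\Omega_p)^{a+b}\iota E_{a,b}(\varphi)$. For a continuous function $H$ on $\BZ_p^2$, let $\int H\,d\mu$ be the value of
$$
\beta\sum_{\substack{m,r\in\BZ_{(p)}\\ mr>0}}\sgn(m)\,\iota\tilde\varphi^p(m,r)\,H(\beta r,\alpha m)\,q^{mr}.
$$
This is a $p$-adic modular function by density of the polynomials. We obtain the claim with $u_1=-\beta\Omega_p$ and $u_2=-\alpha\Omega_p$.
\end{proof}

\section{Cohomological construction of the $L$-values}\label{sec:coh}

We call a type $(j,k)$ {\em non-central} in either of the two cases
$$
j=0\ \text{ and }\ k>n,\qquad\text{or}\qquad(j,k)=(1,-1)\ \text{ and }\ \kappa(\pi)\geq\tfrac52.
$$
In this section $\psi$ is a Hecke character whose type $(j,k)$ is $(0,0)$ or non-central.

\subsection{The cycle}

Fix $U=\prod_wU_w$ with $\Pi_f^U\neq0$, where $w$ runs over the finite places of $K$. We require $U_w\subseteq\Lambda_w^\times$, with equality outside a finite set $S$, and $U_\ell=1+\ell^2\Lambda_\ell$. The arithmetic groups attached to $U$ are then torsion free, and they act freely on $X$.

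The representation $\Pi_\ell$ is generic and unramified, hence a full principal series. Since $n\geq2$, it has strictly more vectors fixed by $1+\ell^2\Lambda_\ell$ than by $1+\ell\Lambda_\ell$. So there are non-zero $\Qb$-rational vectors $v_0,v_1\in\Pi_f^U$ on which $y\in1+\ell\Lambda_\ell$ acts by
$$
1\qquad\text{resp.}\qquad\bfe_\ell(-\ell^{-2}\Tr\langle y_0,y-1\rangle),
$$
for some $y_0\in\Lambda_\ell\setminus\ell\Lambda_\ell$. Put $v=v_0+v_1$, and choose a $\Qb$-rational $v^\vee\in(\Pi_f^\vee)^U$ which vanishes on neither $v_0$ nor $v_1$. Let $\omega,\omega'$ be as in \eqref{eq:coefficient}. The Poincar\'e dual of $\omega\boxtimes\omega'$ is a $\Qb$-rational class
$$
\mathscr Z\in H_{N-1}\big(\mathscr X(U)\times\mathscr X(U),M\boxtimes M^\vee\big).
$$
It is represented by a compact cycle, and it does not depend on $\psi$.

\subsection{Zeta integrals}

Define a Schwartz function $\Phi_\psi=\otimes_w\Phi_w$ on $M_n(\BA_{F,f})$ as follows. If $w\notin S$ and $\psi_w$ is unramified, then $\Phi_w=\one_{\Lambda_w}$. At the other places $w\neq\ell$ we take $\Phi_w=(\psi_w^{-1}\circ\nu)\one_{U_w}$. Finally $\Phi_\ell$ is supported on $1+\ell\Lambda_\ell$, where
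$$
\Phi_\ell(y)=
\begin{cases}
\bfe_\ell(\ell^{-2}\Tr\langle y_0,y-1\rangle),&\text{if $\psi_\ell$ is trivial on $1+\ell\OO_\ell$},\\
\psi_\ell^{-1}(\nu(y)),&\text{otherwise}.
\end{cases}
$$
Each $\Phi_w$ depends only on the restriction of $\psi$ to $\OO_w^\times$.

More generally, a {\em test function for $\psi$} is a $\Qb$-valued Schwartz function $\Phi=\Phi^\ell\otimes\Phi_\ell$, with the same $\Phi_\ell$, such that $\Phi\cdot(\psi\circ\nu)$ is bi-$U$-invariant on $G_f$. We put
$$
Z(s,\Phi,\psi)=\int_{G_f}\Phi(y)\,\psi(\nu(y))\,|\det y|^s\,\langle v^\vee,\Pi_f(y)v\rangle\,dy.
$$

\begin{lem}\label{lem:zeta}
The function $Z(s,\Phi,\psi)$ is the product of $L(s+\half,\pi\otimes\psi)$ and an entire function. If $\psi$ has non-central type, then $Z(0,\Phi_\psi,\psi)\neq0$.
\end{lem}

\begin{proof}
As $\Pi=\pi\otimes|\det|^{n/2}$, the first claim is the local theory of \cite{GJ}. By the choice of $v$ and $v^\vee$, the function $Z(s,\Phi_\psi,\psi)$ is a non-zero constant times $L(s+\half,\pi\otimes\psi)$ with finitely many Euler factors removed.

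For type $(1,-1)$ we evaluate the $L$-function of a unitary cuspidal representation at $\frac32$, where the Euler product converges absolutely \cite{JS}.

For type $(0,k)$ we evaluate at $s_0=(1-k)/2\leq-n/2$ the $L$-function of a unitary cuspidal representation with parameters $\kappa_{\tau,i}+k/2$. The completed $L$-function is non-zero at $s_0$ by the functional equation. Its gamma factor at $s_0$ is $\prod\Gamma_\BC(\half+\kappa_{\tau,i})$, which is finite. By the classification of generic unitary representations \cite{Ta}, the local factors at finite places have poles only in $\re s>-n/2$. So removing some of them does not create a zero at $s_0$.
\end{proof}

\subsection{The kernel}

Represent points of $X$ by elements $h\in\mathcal C$ with $\nu(h)=1$. For $x\in G_\infty$ and $(h_1,h_2)\in X\times X$, put
$$
\|x\|^2=\langle h_2x^\dagger h_1^{-1},x\rangle,\qquad\xi_x=\frac{h_2x^\dagger h_1^{-1}}{\|x\|^2}.
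$$
Thus $\xi_x$ maps $X\times X$ to the complex affine hyperplane $H_x=\{\xi:\langle\xi,x\rangle=1\}$, and
\begin{equation}\label{eq:norm}
\nu(\xi_xx)=|\nu(x)|^2\,\|x\|^{-2nd}>0.
\end{equation}
Let $\eta=\sum_i(-1)^{i-1}\xi_i\,d\xi_1\cdots\widehat{d\xi_i}\cdots d\xi_N$, in the coordinates of a fixed $K$-basis of $V$. For $t\in\BC$, let $\theta_x^t$ be the pullback along $\xi_x$ of the $\End(M)$-valued form
$$
\nu(\xi x)^t\;\rho(\xi)\otimes\rho(x^\dagger)\;\eta.
$$
The latter is holomorphic of top degree on the open subset $\re\nu(\xi x)>0$ of $H_x$. Therefore $\theta_x^t$ is a {\em closed} $(N-1)$-form for {\em every} $t$.

Replacing $(x,h_1,h_2)$ by $(g_1xg_2^{-1},g_1\cdot h_1,g_2\cdot h_2)$ replaces $\xi_x$ by $g_2\xi_xg_1^{-1}$. This linear substitution has determinant $\nu(g_2g_1^{-1})^n$. Hence
\begin{equation}\label{eq:equivariance}
(g_1,g_2)^*\theta^t_{g_1xg_2^{-1}}=M(g_2)\,\theta_x^t\,M(g_1)^{-1},\qquad g_1,g_2\in G_\infty.
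\end{equation}

\begin{lem}\label{lem:fibre}
For $\re t>-1$ we have $\int_{h_1\in X}\theta_1^t=I(t)\cdot{\rm id}_M$. The function $I(t)$ is holomorphic, and non-zero for real $t\geq0$.
\end{lem}

\begin{proof}
By \eqref{eq:equivariance} we may take $h_2=1$. Then $\xi_1$ maps $X$ diffeomorphically onto the bounded convex set $\{\xi\in\mathcal C:\langle\xi,1\rangle=1\}$. On this set $\eta$ is a non-zero multiple of Lebesgue measure, and $\nu(\xi)^t$ is integrable for $\re t>-1$. The integral of $\nu(\xi)^t\rho(\xi)$ commutes with the unitary group, so it is a scalar. It is non-zero for real $t$ because $\tr\rho(\xi)>0$ on $\mathcal C$.
\end{proof}

\subsection{The integral representation}

For a test function $\Phi$ and $g_1,g_2\in G_f$ we define
$$
\mathscr E(s)=\sum_{x\in\GL_n(F)}\Phi(y)\,\psi(\nu(y))\,|\det y|^s\;\theta_x^{j+s},\qquad y=g_1^{-1}xg_2.
$$
Put $\Phi_g(x)=\Phi(g_1^{-1}xg_2)$ and
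$$
\Theta_x=\nu(\xi)^j\,\overline{\nu(x)}^{\,k}\;\rho(\xi)\otimes\rho(x^\dagger)\;\eta.
$$
This form is polynomial in $\xi$ and $\bar x$, even for $k=-1$. By \eqref{eq:norm},
\begin{equation}\label{eq:eisenstein}
\mathscr E(s)=\psi(\nu(g_1^{-1}g_2))\,|\det g_1^{-1}g_2|^s\sum_{x\in V}\Phi_g(x)\,\|x\|^{-2nds}\;\xi_x^*\Theta_x.
\end{equation}
Only invertible $x$ contribute, due to the support of $\Phi_\ell$. For large $\re s$ the series converges locally uniformly, with all its derivatives. By \eqref{eq:equivariance} it defines a closed form on $\mathscr X(U)\times\mathscr X(U)$ with values in $M^\vee\boxtimes M$.

\begin{prp}\label{prop:unfold}
For large $\re s$ we have $\int_{\mathscr Z}\mathscr E(s)=\pm I(j+s)\,Z(s,\Phi,\psi)$.
\end{prp}

\begin{proof}
Represent $\omega$ and $\omega'$ by compactly supported closed forms. Let $p_1,p_2$ be the two projections, and put $t=j+s$. Up to sign, the left hand side is the integral of $\mathscr E(s)\wedge p_1^*\omega\wedge p_2^*\omega'$. We unfold the sum over $x$ against the first factor, using \eqref{eq:equivariance}, and substitute $y=g_1^{-1}g_2$. This gives
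\begin{equation}\label{eq:unfolded}
\pm\int_{G_f}\Phi(y)\,\psi(\nu(y))\,|\det y|^s\,\big(T(y^{-1}\omega),\omega'\big)\,dy,\qquad T\alpha=\int_{h_1\in X}\theta_1^t\wedge p_1^*\alpha.
\end{equation}

To justify the unfolding, give $M$ a metric over $X$ which is equivariant for the subgroup $|\nu(g)|=1$ of $G_\infty$. Then $\omega(\cdot,g)$ and its derivatives are $O(|\det g|^{-n/2})$ on $X$. Let $R$ be the distance from $h_1$ to $h_2$. The form $\theta_1^0$, its derivatives, and the volumes of balls grow at most exponentially in $R$. On the other hand, \eqref{eq:norm} gives $\nu(\xi_1)\leq e^{-\delta R}$ for some $\delta>0$. So for large $\re s$ the form $\theta_1^t$ and its first derivatives decay at any prescribed exponential rate, and all integrals converge absolutely.

Now let $\alpha=y^{-1}\omega$. The geodesic homotopy between $p_1$ and $p_2$ is $G_\infty$-equivariant. It gives $p_1^*\alpha-p_2^*\alpha=d\beta$, where $\beta$ is $\GL_n(F)$-equivariant and, with its derivatives, grows at most exponentially in $R$. Since $\theta_1^t$ is closed, Lemma \ref{lem:fibre} yields
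$$
T\alpha=\pm I(t)\,\alpha\pm d\int_{h_1\in X}\theta_1^t\wedge\beta.
$$
The exact term pairs to zero with $\omega'$. Finally $(y^{-1}\omega,\omega')=(\omega,y\omega')$, so the claim follows from \eqref{eq:coefficient} and \eqref{eq:unfolded}.
\end{proof}

\subsection{Decomposition into simplices}

Choose a basis $\sigma_1^0,\dots,\sigma_N^0$ of $\Lambda/\ell\Lambda$ over $\OO/\ell$ such that all $\langle\sigma_i^0,1\rangle$ are non-zero, and all coordinates of $1$ and of $y_0$ are non-zero. Such a basis exists: for a random basis each of these $3N$ conditions fails with probability less than $\ell^{-2}$.

We call a $K$-basis $\sigma$ of $V$ {\em adapted} if each $\sigma_i$ lies in $\Lambda_\ell$ and reduces to $\sigma_i^0$. It defines coordinates
$$
x_i=\langle\sigma_i,x\rangle,\qquad\xi=\sum_ir_i\sigma_i.
$$

\begin{lem}\label{lem:adapted}
Let $\sigma$ be adapted. In the coordinates $x_i$, the function $\Phi_\ell$ is a sum of functions with disjoint supports, each of which is a root of unity times a product of functions \eqref{eq:basic}. In particular, if $g_1$ and $g_2$ are trivial at $\ell$, then $\Phi_g$ is a linear combination of basic functions.
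\end{lem}

\begin{proof}
The coordinates identify $\Lambda_\ell$ with $\OO_\ell^N$, and they are units on $1+\ell\Lambda_\ell$. In the first case of the definition of $\Phi_\ell$, we have $\langle y_0,x\rangle=\sum y_ix_i$ with units $y_i$. This proves the claim with $c=2$.

In the second case $\psi_\ell$ has conductor $\ell^c$ with $c\geq2$. For $x\in1+\ell\Lambda_\ell$ and $z\in\Lambda_\ell$ we have
$$
\nu(x+\ell^{c-1}z)\equiv\nu(x)\big(1+\ell^{c-1}\langle1,z\rangle\big)\pmod{\ell^c}.
$$
Hence on each coset of $\ell^{c-1}\Lambda_\ell$ in its support, $\Phi_\ell(x)$ is a root of unity times $\bfe_\ell(\ell^{-c}\Tr(u\langle1,x\rangle))$, with $u\in\OO_\ell^\times$. The coordinates of $1$ are units, so the claim follows.
\end{proof}

For adapted $\sigma$, let $E_\sigma(\Phi;R)$ be the bilinear expression in a linear combination $\Phi$ of basic functions and a polynomial $R(\xi,\bar x)$ which is given by
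$$
E_\sigma\Big(\prod_i\varphi_i(x_i);\ \prod_ir_i^{a_i-1}\bar x_i^{\,b_i}\Big)=\prod_iE_{a_i,b_i}(\varphi_i).
$$

\begin{thm}\label{thm:formula}
There is a finite set of triples $\Delta=(g,\sigma,R)$, independent of $\psi$ and $\Phi$, with the following property. Here $g=(g_1,g_2)\in G_f^2$ is trivial at $\ell$ and at almost all places, $\sigma$ is an adapted basis, and $R(\xi,\bar x)$ is a $\Qb$-linear combination of the entries of $\rho(\xi)\otimes\rho(x^\dagger)$. For every test function $\Phi$ for $\psi$, the number
\begin{equation}\label{eq:P}
\mathscr P(\Phi,\psi):=\sum_\Delta\psi(\nu(g_1^{-1}g_2))\;E_\sigma\Big(\Phi_g;\ \nu(\xi)^j\,\overline{\nu(x)}^{\,k}R\Big)
\end{equation}
equals $C_{j,k}\,Z(0,\Phi,\psi)$, for a constant $C_{j,k}\in\BC^\times$.
\end{thm}

\begin{proof}
The components of $\mathscr X(U)\times\mathscr X(U)$ are the quotients $\Gamma_g\backslash(X\times X)$ for finitely many $g=(g_1,g_2)$. By weak approximation we may take each $g$ to be trivial at $\ell$, and at almost all places. Then $\Gamma_g$ consists of pairs congruent to $1$ modulo $\ell^2$, and $\Phi_g$ is $\Gamma_g$-invariant.

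Represent $\mathscr Z$ by a simplicial cycle in a smooth triangulation. Let $T$ be the barycentric subdivision of its support. The vertices of $T$ are labelled by $1,\dots,N$, in such a way that each $(N-1)$-simplex has one vertex of each label. Let $\widetilde T$ be the preimage of $T$ in the copies of $X\times X$. To each vertex $e$ of $\widetilde T$ with label $i$ we attach a vector $\sigma_e\in V\cap\Lambda_\ell$ reducing to $\sigma_i^0$. Since $\Gamma_g$ acts freely on the vertices and trivially on $\Lambda/\ell\Lambda$, we can do so equivariantly for the action $\xi\mapsto\gamma_2\xi\gamma_1^{-1}$. Each $(N-1)$-simplex of $\widetilde T$ now carries an adapted basis.

Let $x$ be in the support of $\Phi_g$. Then every $\langle\sigma_e,x\rangle$ is an $\ell$-adic unit, hence non-zero. In barycentric coordinates $t_e$ we may therefore define
$$
\xi_x^\flat=\sum_et_e\frac{\sigma_e}{\langle\sigma_e,x\rangle},\qquad\Xi_x=(1-u)\,\xi_x+u\,\xi_x^\flat:\ \widetilde T\times[0,1]\to H_x.
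$$
On the prism over each $(N-1)$-simplex put
$$
\mathscr F(s)=\rsum\Phi_g(x)\,\|x\|^{-2nds}\;\Xi_x^*\Theta_x,
$$
using the adapted coordinates of that simplex. The coefficients of $\Xi_x^*\Theta_x$ are polynomials in the $1/x_i$ and in smooth homogeneous functions of $x\neq0$. So they are symbols, and they depend smoothly on the point of the prism. By Lemmas \ref{lem:sum} and \ref{lem:adapted}, the form $\mathscr F(s)$ is smooth on each prism and entire in $s$.

For large $\re s$ it is an ordinary sum. It is then $\Gamma_g$-equivariant, and its restrictions to common faces agree. Both properties persist for all $s$. Moreover $\mathscr F(0)$ is closed, because $\rsum$ commutes with $d$ and $\Theta_x$ is closed on $H_x$. By Stokes' theorem, on each component the integrals of $\mathscr F(0)$ over $\mathscr Z$ at $u=0$ and at $u=1$ agree. We multiply them by $\psi(\nu(g_1^{-1}g_2))$ and sum over the components.

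At $u=0$ the result is $\pm I(j)Z(0,\Phi,\psi)$. This follows from \eqref{eq:eisenstein} and Proposition \ref{prop:unfold} by analytic continuation.

At $u=1$ we have $r_i=t_i/x_i$ on a simplex with basis $\sigma$. Dirichlet's integral gives
$$
\int(\xi_x^\flat)^*\Big(\prod_ir_i^{a_i-1}\,\eta\Big)=\pm\frac{\det\sigma}{(\sum_ia_i-1)!}\prod_i\frac{(a_i-1)!}{x_i^{a_i}}.
$$
All monomials $\prod r_i^{a_i-1}\bar x_i^{b_i}$ occurring in $\Theta_x$ have the same total degrees
\begin{equation}\label{eq:degrees}
A=\sum_ia_i=|\lambda|+jnd+N,\qquad B=\sum_ib_i=|\lambda|+knd.
\end{equation}
We take one triple $\Delta$ for each $(N-1)$-simplex of $T$, after choosing a lift to $\widetilde T$. The coefficient of this simplex in $\mathscr Z$ is a $\Qb$-rational linear form on $\End(M)$. We let $R$ be $\pm\det\sigma$ times its value on $\rho(\xi)\otimes\rho(x^\dagger)$. By the multiplicativity in Lemma \ref{lem:sum}, the result at $u=1$ is
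$$
\frac{\Omega^{A+B}}{(A-1)!}\Big(\frac{\sqrt D}{2\bpi}\Big)^B\mathscr P(\Phi,\psi).
$$
Since $I(j)\neq0$, this proves the theorem.
\end{proof}

\section{Congruences and heights}\label{sec:cong}

In this section $(j,k)$ is a non-central type. For $\psi$ of this type we write $\mathscr P(\psi)=\mathscr P(\Phi_\psi,\psi)$. By Lemma \ref{lem:zeta} and Theorem \ref{thm:formula},
\begin{equation}\label{eq:nonzero}
\mathscr P(\psi)\neq0.
\end{equation}

We fix $p_0\geq5$, independent of $(j,k)$ and $\psi$, such that every prime $p\geq p_0$ has the following properties. It is unramified in $F$, prime to $h_K$ and to $S$, and of good reduction for our model of $\BC/\Omega\OO$. For every $\Delta$, the pair $g$ is trivial at $p$ and $\sigma$ is a basis of $\Lambda_p$. The polynomials $R$, and the polynomials $R/\overline{\nu(x)}^2$ if $\kappa(\pi)\geq\frac52$, have coefficients integral above $p$. We enlarge $p_0$ once more in the next proof.

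We call $p$ {\em good for} an ideal $\fg$ if $p\geq p_0$, $p$ splits in $K$, and
$$
p\nmid\fN(\fg)\cdot\#(\OO/\fg)^\times.
$$

\subsection{The height bound}

\begin{prp}\label{prop:height}
If $\psi$ has conductor $\fg$, then $\mathscr P(\psi)$ is algebraic and
$$
\hgt(\mathscr P(\psi))\ll|k|\log(2|k|\fN(\fg)).
$$
It lies in a number field unramified at all primes which are good for $\fg$.
\end{prp}

\begin{proof}
Consider one triple $\Delta$, and put $\Phi=\Phi_\psi$. In the coordinates $x_i$, the function $\Phi_g$ is supported on $(J^{-1}\OO)^N$ and periodic modulo $(J\OO)^N$, where $J$ is a fixed multiple of $\fN(\fg)$. Apply Lemma \ref{lem:adapted}, and decompose the part away from $\ell$ into characteristic functions of cosets. This writes $\Phi_g$ as a sum of at most $J^{4N}$ terms $\zeta\prod_i\varphi_i(x_i)$, with $\varphi_i$ as in Lemma \ref{lem:size}. All roots of unity involved have order dividing $J\cdot\#(\OO/\fg)^\times$.

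The polynomial in \eqref{eq:P} has bounded degree in the $r_i$, and degree $O(|k|)$ in the $\bar x_i$. Its coefficients lie in a fixed number field. They have a common denominator of size $e^{O(|k|)}$, and their conjugates are of size $e^{O(|k|)}$. By Lemma \ref{lem:size}, the value of $E_\sigma$ in \eqref{eq:P} thus has denominator and conjugates bounded by $(2|k|J)^{O(|k|)}$. For $p_0$ large enough, it lies in a field unramified at the good primes.

For $z=\nu(g_1^{-1}g_2)$, write $z^{h_K}=\alpha u$ with $\alpha\in K^\times$ and $u\in\widehat\OO^\times$. Then $\alpha$ is a unit at all $p\geq p_0$, and $\psi(z)^{h_K}=\alpha^{-j}\bar\alpha^k\psi(u)$. Hence $\psi(z)$ has height $O(|k|)$, is a unit above all $p\geq p_0$, and generates a field unramified at the good primes. The number of triples is fixed, so the claim follows.
\end{proof}

\subsection{The Kummer congruence}

Let $p\geq p_0$ be split, and let $\iota:\Qb\to\BC_p$. We say that a finite order Hecke character $\chi$ {\em has type $(j,k)$ at $\iota$} if it is trivial on $1+p\OO_p$ and
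$$
\iota\chi(u)\equiv u_\fp^j\,u_\fpb^{-k},\qquad u\in\OO_p^\times.
$$

\begin{prp}\label{prop:kummer}
For every $\psi$ of type $(j,k)$ which is unramified at $p$, we have $|\iota\mathscr P(\psi)|\leq1$.

Suppose that $\chi$ has type $(j,k)$ at $\iota$ and that $L(\half,\pi\otimes\chi)=0$. Then $|\iota\mathscr P(\psi)|<1$ for some such $\psi$ which agrees with $\chi$ on $\prod_{w\nmid p}\OO_w^\times$.
\end{prp}

\begin{proof}
For each $\Delta$, decompose the prime-to-$p$ part of $(\Phi_\psi)_g$ as in the previous proof, and take products of the measures of Lemma \ref{lem:katz}. We identify $\BZ_p^N\times\BZ_p^N$ with $\Lambda_\fp\times\Lambda_\fpb$ through $\xi=\sum r_i\sigma_i$ and $m_i=\langle\sigma_i,x\rangle$. This gives an $\OO_{\BC_p}$-valued measure $\mu_\Delta$ on $\Lambda_\fp\times\Lambda_\fpb$.

A polynomial in $r_i$ and $\bar x_i$ becomes a function on $\Lambda_\fp\times\Lambda_\fpb$ by applying $\iota$ to its coefficients and substituting $m_i$ for $\bar x_i$. In this way $\overline{\nu(x)}$ becomes the function $\nu(x)$ on $\Lambda_\fpb$. The degrees \eqref{eq:degrees} depend neither on the monomial nor on $\Delta$. Therefore, up to a unit,
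\begin{equation}\label{eq:psiintegral}
\iota\mathscr P(\psi)=\sum_\Delta\iota\psi(\nu(g_1^{-1}g_2))\int\nu(\xi)^j\,\nu(x)^k\,\iota R\;d\mu_\Delta.
\end{equation}
This proves the first assertion.

Now let $\chi$ be as in the statement. Let $\varepsilon$ be the character of $\widehat\OO^\times$ which agrees with $\chi$ away from $p$ and is trivial at $p$. For $\zeta\in\OO^\times$ we have $\chi(\zeta)=1$. As $p\geq5$, this implies $\varepsilon(\zeta)=\zeta^{-j}\bar\zeta^k$. So $\varepsilon$ extends to a Hecke character $\psi$ of type $(j,k)$. The character
$$
z\mapsto\iota\psi(z)\,z_\fp^j\,z_\fpb^{-k}
$$
is trivial on $K^\times$, takes unit values, and is congruent to $\iota\chi$ on $\widehat\OO^\times$. After twisting $\psi$ by a character of the class group, it is congruent to $\iota\chi$ everywhere. In particular $\iota\psi\equiv\iota\chi$ on the ideles $\nu(g_1^{-1}g_2)$.

Define $f_2$ on $\Lambda_\fpb$ to be $\chi_\fpb^{-1}\circ\nu$ on the units and $0$ elsewhere. If $j=0$, put $f_1=1$ on $\Lambda_\fp$; in this case $\chi_\fp$ is unramified. If $j=1$, let $f_1$ be $\chi_\fp\circ\nu$ on the units of $\Lambda_\fp$ and $0$ elsewhere. Let $\Phi$ agree with $\Phi_\psi$ away from $p$, and put
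$$
\Phi_p(x)=\one_{\Lambda_\fpb}(x_\fpb)\,f_2(x_\fpb)\int_{\Lambda_\fp}f_1(\xi)\,\bfe_p(\langle\xi,x_\fp\rangle)\,d\xi.
$$
A change of variables shows that $\Phi_p\cdot(\chi\circ\nu)$ is bi-$\Lambda_p^\times$-invariant. Hence $\Phi$ is a test function for $\chi$. By Lemma \ref{lem:katz} we have, up to a unit and with the same measures,
\begin{equation}\label{eq:chiintegral}
\iota\mathscr P(\Phi,\chi)=\sum_\Delta\iota\chi(\nu(g_1^{-1}g_2))\int\iota f_1(\xi)\,\iota f_2(x)\,\iota R\;d\mu_\Delta.
\end{equation}

The integrands in \eqref{eq:psiintegral} and \eqref{eq:chiintegral} are congruent. Indeed, $\iota f_1(\xi)\equiv\nu(\xi)^j$ for all $\xi$, and $\iota f_2(x)\equiv\nu(x)^k$ if $x$ is a unit. If $x$ is not a unit, then $f_2(x)=0$. In that case also $\nu(x)^k\iota R\equiv0$, because this polynomial is divisible by $\nu(x)$. For $k=-1$ this is where we use $\kappa(\pi)\geq\frac52$.

By Lemma \ref{lem:zeta} and Theorem \ref{thm:formula}, the vanishing of $L(\half,\pi\otimes\chi)$ implies $\mathscr P(\Phi,\chi)=0$. Therefore $\iota\mathscr P(\psi)\equiv0$.
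\end{proof}

\subsection{Varying the prime}

Write $o_p(\chi)$ for the order of the restriction of $\chi$ to $\OO_p^\times$. Given a character $\varepsilon$ of $\widehat\OO^\times$ of conductor $\fg$, let $\mathscr B(\varepsilon,j,k)$ be the set of pairs $(p,\chi)$ satisfying the following conditions:
\begin{itemize}
\item[(i)] $p$ is good for $\fg$;
\item[(ii)] $\chi$ has finite order, agrees with $\varepsilon$ on $\prod_{w\nmid p}\OO_w^\times$, and has type $(j,k)$ at some $\iota:\Qb\to\BC_p$;
\item[(iii)] $L(\half,\pi\otimes\chi)=0$.
\end{itemize}

\begin{thm}\label{thm:liouville}
The set $\mathscr B(\varepsilon,j,k)$ is finite, and
$$
\sum_{(p,\chi)\in\mathscr B(\varepsilon,j,k)}\frac{\log p}{o_p(\chi)}\ll|k|\log(2|k|\fN(\fg)).
$$
\end{thm}

\begin{proof}
Let $\alpha$ be the product of the $\mathscr P(\psi)$ over the at most $h_K$ Hecke characters $\psi$ of type $(j,k)$ which extend $\varepsilon$. By \eqref{eq:nonzero} we have $\alpha\neq0$. For good $p$, let $\delta_p$ be the proportion of embeddings $\iota:\BQ(\alpha)\to\BC_p$ with $|\iota\alpha|<1$. Only finitely many $\delta_p$ are non-zero.

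By Proposition \ref{prop:height}, good primes are unramified in $\BQ(\alpha)$. So $|\iota\alpha|<1$ implies $|\iota\alpha|\leq1/p$, and we obtain
$$
\sum_{p\ \rm good}\delta_p\log p\leq\hgt(\alpha^{-1})=\hgt(\alpha)\ll|k|\log(2|k|\fN(\fg)).
$$

Let $(p,\chi)\in\mathscr B(\varepsilon,j,k)$ and $o=o_p(\chi)$. Whether $\chi$ has type $(j,k)$ at $\iota$ depends only on the restriction of $\iota$ to $K(\mu_o)$, a field of degree at most $2o$. So it holds for a proportion at least $1/(2o)$ of the embeddings of any number field containing $K(\mu_o,\alpha)$. For all of these, $|\iota\alpha|<1$ by Proposition \ref{prop:kummer}. Conversely, $\iota$ determines the restriction of $\chi$ to $\OO_p^\times$, and hence determines $\chi$ up to $h_K$ possibilities. Thus for each $p$,
$$
\sum_{\chi:\ (p,\chi)\in\mathscr B(\varepsilon,j,k)}\frac1{o_p(\chi)}\leq2h_K\,\delta_p.
$$
Both claims follow.
\end{proof}

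\section{On the density of vanishing twists}\label{sec:count}

We now prove Theorem \ref{thm:main}. We call a character {\em exceptional} if the corresponding central value vanishes. We may assume that $Q$ is large.

\subsection{Hecke characters}

\begin{prp}\label{prop:count}
Let $\varepsilon$ be a character of $\widehat\OO^\times$ with conductor $\fg$ of norm at most $Q$, and put $P=Q/\fN(\fg)$. Consider the finite order characters $\chi$ of conductor $\fg\fq$, where $p=\fN(\fq)\leq P$ is a prime good for $\fg$, which agree with $\varepsilon$ on the units away from $p$. The number of exceptional ones is $O(P^{3/2}\log^3Q)$.
\end{prp}

\begin{proof}
Put $o=o_p(\chi)$, a divisor of $p-1$. For given $o$ there are $O(P/o)$ primes $\fq$, and $O(o)$ characters for each of them. So the characters with $o\leq\sqrt P$ contribute $O(P^{3/2})$.

For the remaining ones, $e=(p-1)/o$ is at most $\sqrt P$. Choose $\iota$ with $\fpb=\fq$. Then $\iota\chi(u)\equiv u_\fpb^{-er}$ on $\OO_p^\times$, for some integer $r$ which we may take prime to $oD$. By the prime number theorem for progressions modulo $D$, there is a prime $k'$ with
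$$
k'\equiv r\pmod D,\qquad k'\nmid o,\qquad n<k'\ll\log Q.
$$
The automorphism of $\BQ(\mu_{oD})$ given by $k'r^{-1}$ fixes $\BQ(\mu_D)$, and therefore fixes $K$. Compose $\iota$ with an extension of it to $\Qb$. At the new embedding $\chi$ has type $(0,ek')$, which is non-central.

So if $\chi$ is exceptional, then $(p,\chi)\in\mathscr B(\varepsilon,0,ek')$. As $o\leq P/e$, Theorem \ref{thm:liouville} bounds the number of such $\chi$, for given $e$ and $k'$, by
$$
O\Big(\frac Pe\cdot ek'\log Q\Big)=O(P\log^2Q).
$$
It remains to sum over $e\leq\sqrt P$ and $k'\ll\log Q$.
\end{proof}

Taking $\fg=\OO$ proves the bound for prime conductors in Theorem \ref{thm:main} (i). Indeed, the inert primes, the ramified primes and the primes below $p_0$ account for only $O(Q^{3/2})$ characters.

For general conductors $\ff$, put $Y=\exp(\sqrt{\log Q})$, and let $p$ be the largest prime factor of $\fN(\ff)$. Each conductor carries $O(Q)$ characters. By Rankin's method with $\delta=1/\log Y$, the number of $\ff$ with $p\leq Y$ is at most
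$$
Q^{1-\delta}\prod_{q\leq Y}(1-q^{\delta-1})^{-2}\ll\frac QY(\log Y)^{6}.
$$
The number of $\ff$ with $p>Y$ and $p^2\mid\fN(\ff)$ is $O(Q/Y)$.

In the remaining case $p$ splits and $\ff=\fg\fq$, where $\fN(\fq)=p$ and all prime factors of $\fN(\fg)$ are smaller than $p$. Every prime factor of $\#(\OO/\fg)^\times$ divides $q(q^2-1)$ for some prime $q<p$. Hence $p$ is good for $\fg$. There are at most $\fN(\fg)$ choices for $\varepsilon$. By Proposition \ref{prop:count}, the number of exceptional characters in this case is
$$
\ll\sum_{\fN(\fg)\leq Q/Y}\fN(\fg)\Big(\frac Q{\fN(\fg)}\Big)^{3/2}\log^3Q\ll\frac{Q^2\log^3Q}{\sqrt Y}.
$$
This proves Theorem \ref{thm:main} (i).

\subsection{Dirichlet characters}

Assume $\kappa(\pi)\geq\frac52$, so that the type $(1,-1)$ is non-central. We call a primitive Dirichlet character $\chi$ of conductor $m$ {\em faithful at $p$} if $p$ splits in $K$, $p$ divides $m$ exactly once, and the $p$-component of $\chi$ has order $p-1$.

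In that case, regarding $\chi$ as an idele class character, there is an embedding $\iota$ with $\iota\chi(u)\equiv u$ on $\BZ_p^\times$. Then $\chi\circ N_{K/\BQ}$ has type $(1,-1)$ at $\iota$. The map $\chi\mapsto\chi\circ N_{K/\BQ}$ is at most two-to-one. So the finiteness of $\mathscr B(1,1,-1)$ proves the last assertion of Theorem \ref{thm:main} (ii).

Put $Y=\log^2Q$. We first discard the conductors $m\leq Q$ which are divisible by two primes $p$ and $q$ with $p>Y$ and $q\equiv\pm1\pmod p$. Their number is
$$
\ll\sum_{p>Y}\frac{Q\log Q}{p^2}\ll\frac Q{\log Q},
$$
so they carry $O(Q^2/\log Q)$ characters.

Among the other characters, consider those which are faithful at some $p>Y$. Write $\chi=\chi'\chi_p$, where $\chi'$ has conductor $m'=m/p$. Then $p$ is good for every divisor of $m'\OO$. For fixed $\chi'$ we have $o_p(\chi\circ N_{K/\BQ})\leq Q/m'$, so Theorem \ref{thm:liouville} bounds the number of exceptional pairs $(p,\chi_p)$ by $O((Q/m')\log Q)$. Summing over $\chi'$ and over $m'\leq Q/Y$ gives $O(Q^2/\log Q)$.

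It remains to count the characters which are faithful at no prime $p>Y$. Let $\phi$ be Euler's function. Define a multiplicative function $f$ by $f(p)=1-\phi(p-1)/p$ for split $p>Y$, and $f=1$ on all other prime powers. At most $mf(m)$ of the characters in question have conductor $m$. The standard upper bound for sums of multiplicative functions with values in $[0,1]$ \cite[Theorem 01]{HT} gives
$$
\sum_{m\leq Q}mf(m)\ll Q^2\exp\Big(-\sum_{\substack{Y<p\leq Q\\ p\ \rm split}}\frac{\phi(p-1)}{p^2}\Big).
$$
By the Brun-Titchmarsh inequality, $(p-1)/\phi(p-1)$ is bounded on average over the primes. Hence $\phi(p-1)/p$ is bounded below on a set of split primes of positive lower density. The sum in the exponent is therefore at least $c\log\log Q$ for some $c>0$. This completes the proof of Theorem \ref{thm:main}.

\end{document}
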